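\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}
\usepackage{thmtools}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Lemma,numberlike=thm]{lem}
\declaretheorem[name=Proposition,numberlike=thm]{pop}
\declaretheorem[name=Corollary,numberlike=thm]{cor}
\declaretheorem[name=Definition,style=definition,numberlike=thm]{dfn}
\declaretheorem[name=Remark,style=definition,numberlike=thm]{rem}
\declaretheorem[name=Example,style=definition,numberlike=thm]{exa}
\newenvironment{claim}{\par\smallskip\noindent\underline{Claim}:\space}{\par}
\newenvironment{claimproof}{\par\noindent\underline{Proof}:\space}{\hfill$\blacksquare$\par\smallskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rc}{\mathcal R}
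\newcommand{\ma}{\measuredangle}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\CBA}{CBA}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}

\title[Negatively curved Lorentzian spaces]{Global hyperbolicity and rigidity of negatively curved Lorentzian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a timelike geodesically complete spacetime whose timelike sectional curvature is bounded below by a positive constant is globally hyperbolic. No causality, symmetry or topological assumption is made. In particular, such a spacetime is never compact, which extends the theorem of Calabi and Markus to variable curvature. We show that in dimension at least three de Sitter space is the only such spacetime with cocompact isometry group, identify the timelike ideal boundary with the causal boundary in the future one-connected case, and prove a Calabi--Markus theorem for Lorentzian length spaces. Finally, when the curvature bound is zero, we show that a non-meagre set of bounded timelike geodesics forces the spacetime to be a compact quotient of a static product.
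\medskip

\noindent
\emph{Keywords:} global hyperbolicity, geodesic completeness, Calabi--Markus phenomenon, timelike curvature bounds, ideal boundary, Lorentzian length spaces
\medskip

\noindent
\emph{MSC2020:} 53C50, 53C24, 53C23, 53B30, 57S30.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Riemannian completeness has two standard Lorentzian counterparts, \textit{geodesic completeness} and \textit{global hyperbolicity}, and neither implies the other. A slab in Minkowski space is globally hyperbolic and incomplete, while anti-de Sitter space and flat tori are complete and not globally hyperbolic. Theorems of Hopf--Rinow type therefore either assume global hyperbolicity \cite{Bee76,HR26} or replace geodesic completeness by an order-theoretic condition \cite{Min26}. Positive constant curvature is an exception. Calabi--Markus \cite{CM62} showed that only finite groups act properly discontinuously on de Sitter space of dimension at least three, so that its time-oriented quotients are globally hyperbolic and never compact. Kobayashi \cite{Kob01} conjectured that non-compactness and finiteness of the fundamental group persist under a positive lower bound on the sectional curvature. If the bound is imposed on all planes, the curvature is constant by a theorem of Kulkarni \cite{Kul79}, so the question of variable curvature is left untouched. Mukuno \cite{Muk11,Muk14,Muk17} pursued that question for metrics with a given product or submersion structure, in part under the curvature condition of Andersson--Howard \cite{AH98}.

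A bound on \textit{timelike} planes alone does leave room for variable curvature. It is also the bound used in the synthetic theory of Kunzinger--S\"amann \cite{KS18}, where the inequality $K\geq\kappa$ on timelike planes becomes an upper curvature bound in the sense of triangle comparison, denoted by $\CBA(\kappa)$. Thus de Sitter space plays the role of hyperbolic space, and we call the cases $\kappa>0$ and $\kappa=0$ \textit{negatively} and \textit{non-positively curved}. The smooth theory goes back to Flaherty \cite{Fla75}, Harris \cite{Har82} and Beem--Ehrlich \cite[Ch.~11]{BEE96}. Recent synthetic results include a Cartan--Hadamard theorem \cite{EG25}, a splitting theorem \cite{BBC26}, and the construction by Burgos--Che--Prados-Abad \cite{BCP26} of a \textit{timelike ideal boundary}, whose components are $\CAT(-1)$ spaces. Each of these three takes global hyperbolicity or a global curvature bound as a hypothesis.

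In the context of $\CAT(0)$ spaces, the main use of the ideal boundary is the study of compact quotients and cocompact isometry groups, which culminates in the rank rigidity theorem \cite{Bal85,BS87,EH90}. There, negatively curved examples are abundant and flexible. It is natural to ask what the Lorentzian examples look like.

In this manuscript, we show that completeness leaves no such flexibility. Our main result, obtained as \autoref{thm:gh} and \autoref{cor:closed}, is the following.

\begin{thm}\label{thm:A}
Let $M$ be a timelike geodesically complete spacetime whose sectional curvature is at least $\kappa>0$ on all timelike planes. Then $M$ is globally hyperbolic and null geodesically complete. In particular, no closed Lorentzian manifold with this curvature bound is timelike geodesically complete.
\end{thm}

This gives the non-compactness part of Kobayashi's conjecture in Lorentzian signature with the bound imposed only on timelike planes, and it contains the theorem of Calabi--Markus (\autoref{cor:finite}). The part about the fundamental group fails under this weaker bound (\autoref{ex:warped}).

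Calabi and Markus argue that any two equators of de Sitter space meet. In variable curvature there are no equators, and we use the edge of a long causal diamond instead. A timelike geodesic which leaves the top vertex towards the past, at a definite angle from the axis, comes close to the light cone of the bottom vertex within a bounded proper time. Completeness then keeps this point of the diamond within bounded reach of both vertices, and this bounds the length of the diamond.

The same estimates determine the structure at infinity. In \autoref{thm:boundary} we show that, for future one-connected spacetimes as in \autoref{thm:A}, the timelike ideal boundary coincides as a set with the causal boundary of Geroch--Kronheimer--Penrose \cite{GKP72} and is a topological manifold. They also give a rigidity theorem for isometry groups which need not act properly.

\begin{thm}\label{thm:B}
Let $M$ be as in \autoref{thm:A} and of dimension at least three. If the isometry group of $M$ acts cocompactly, then $M$ is isometric to a de Sitter space.
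\end{thm}

The obstruction to compact quotients does not depend on smoothness. With the terminology of \autoref{sec:synthetic}, we prove the following.

\begin{thm}\label{thm:C}
Let $Y$ be a globally hyperbolic, regular and finitely compact Lorentzian length space which satisfies $\CBA(1)$ globally and has a null ray starting at each point. Let $\Gamma$ act properly on $Y$ by isometries. Then, for each compact set $A\subset Y$, only finitely many $\gamma\in\Gamma$ satisfy $J^+(A)\cap\gamma A\neq\varnothing$. In particular, the action is not cocompact.
\end{thm}

In the final sections we turn to the case $\kappa=0$ and to examples. Now compact quotients exist, namely those of products $-dt^2+g_X$ with $X$ a Hadamard manifold. On a closed Riemannian manifold the velocity of each geodesic stays in a compact set, and we show that a small amount of this behaviour already characterizes the products. Call a timelike geodesic \textit{bounded} if its velocity stays in a compact subset of $TM$.

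\begin{thm}\label{thm:D}
Let $M$ be a spacetime whose sectional curvature is non-negative on all timelike planes. Then the initial velocities of bounded geodesics form a non-meagre subset of the unit timelike tangent bundle if and only if $M$ is compact and carries a parallel timelike vector field. In that case the universal cover of $M$ is isometric to $(\R\times X,-dt^2+g_X)$ for a Hadamard manifold $X$.
\end{thm}

Boundedness cannot be replaced by completeness here. We do not classify the closed complete spacetimes with $\kappa=0$; see \autoref{rem:open}.

\section{Preliminaries}

\subsection{Timelike curvature bounds}

In this subsection we fix notation, following \cite{BEE96,ON83}. A \textit{spacetime} is a smooth, connected, time-oriented Lorentzian manifold $(M,g)$ of dimension $n+1\geq2$ and signature $(-,+,\dots,+)$. If $p\leq q$ and $p\neq q$, then $p$ and $q$ are joined by a future-directed causal broken geodesic, and by a timelike one if $p\ll q$.

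We denote by $\pi\colon SM\to M$ the bundle of future-directed unit timelike vectors. Its fiber $H_p$ is a hyperbolic space, with metric tensor $g_H$ and distance given by $\cosh\ma(v,w)=-g(v,w)$. For $A\subset SM$ and $\alpha\geq 0$ we set
\[
A(\alpha)=\{w\in SM : \ma(v,w)\leq\alpha\ \text{ for some } v\in A\cap H_{\pi(w)}\},
\]
which is compact if $A$ is. The geodesic with initial velocity $v$ is $\gamma_v$, and $\phi_tv=\gamma_v'(t)$ is the geodesic flow on $SM$. It preserves the Liouville measure, which is smooth and positive on open sets.

For $v\in SM$, the \textit{tidal operator} $\Rc_v=-R(\cdot,v)v$ is self-adjoint on the positive definite space $v^\perp$. Our sign convention is such that normal Jacobi fields satisfy $J''=\Rc J$. For a unit vector $e\in v^\perp$, the sectional curvature of the plane spanned by $v$ and $e$ is $g(\Rc_ve,e)$.

\begin{dfn}\label{def:cba}
A spacetime \textit{satisfies $\CBA(\kappa)$} if $\Rc_v\geq\kappa$ for all $v\in SM$.
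\end{dfn}

For strongly causal spacetimes this agrees with the triangle comparison condition of the same name \cite{BKOR25}. If $\kappa>0$, we may and will rescale the metric so that $\kappa=1$.

\subsection{The future cone of a point}

Since $M$ is not assumed to be causal, its time separation may be identically infinite. We work instead in tangent spaces, as Flaherty \cite{Fla75} did. Let $C_p\subset T_pM$ be the set of future-directed timelike vectors in the domain of $\exp_p$. We write its points as $r\theta=(r,\theta)$, with $r>0$ and $\theta\in H_p$. If $M$ is future timelike geodesically complete, then $C_p=(0,\infty)\times H_p$.

\begin{lem}\label{lem:rauch}
Let $M$ satisfy $\CBA(0)$. Then $\exp_p\colon C_p\to M$ is a local diffeomorphism, and the pulled-back metric has the form $-dr^2+g_r$. The operator $S=\nabla\bd_r$ is self-adjoint and vanishes on $\bd_r$. Moreover, on $\bd_r^\perp$:
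\begin{enumerate}
\item $S\geq 1/r$ and $g_r\geq r^2g_H$;
\item if $M$ satisfies $\CBA(1)$, then $S\geq\coth r$ and $g_r\geq\sinh^2(r)\,g_H$;
\item if $\Rc\leq\Lambda^2$ along the radial geodesic, then $S\leq\Lambda\coth(\Lambda r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Along a radial geodesic, $J''=\Rc J$ with $\Rc\geq\kappa$ is the Jacobi equation of a Riemannian geodesic along which the curvature is at most $-\kappa$. Hence there are no conjugate points. The form of the metric is the Gauss lemma, and the estimates are the Rauch and Riccati comparison theorems \cite{EsH90} for $S'+S^2=\Rc$.
\end{proof}

From now on $C_p$ carries the pulled-back metric, and we identify its tangent vectors with their images in $TM$. In particular, $\bd_r$ at $(r,\theta)$ is $\phi_r\theta$. We define
\[
\delta(a)=\int_a^\infty\frac{dr}{\sinh r}<\infty\quad(a>0),\qquad \alpha_0=\cosh^{-1}\bigl(\coth^2 1\bigr).
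\]

\begin{lem}\label{lem:estimates}
Let $M$ satisfy $\CBA(1)$ and let $c$ be a causal curve in $C_p$.
\begin{enumerate}
\item\label{it:angular} The function $r$ is strictly monotone along $c$ and changes by at least the length of $c$. If $r\geq a$ on $c$, then $\theta\circ c$ has length at most $\delta(a)$ in $H_p$.
\item\label{it:ode} If $c$ is an affinely parametrized null geodesic, then $\cosh(r\circ c)$ is concave. If $c$ is a unit speed timelike geodesic, then for $s\geq0$
\begin{equation}\label{eq:hinge}
\cosh r(c(s))\leq\cosh r_0\cosh s\pm\sinh r_0\sinh s\cosh\alpha .
\end{equation}
Here $r_0=r(c(0))$, the sign is the one for which $\pm c'(0)$ is future-directed, and $\alpha=\ma(\pm c'(0),\bd_r)$.
\item\label{it:angle} If $c$ is a future-directed timelike geodesic segment of length $1$, then its final unit velocity makes an angle at most $\alpha_0$ with $\bd_r$.
\end{enumerate}
\end{lem}

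\begin{proof}
Item \eqref{it:angular} follows from $r'^2\geq -g(c',c')+\sinh^2(r)\,g_H(\theta',\theta')$.

Let $c$ be a geodesic with $g(c',c')=-\epsilon$, where $\epsilon\in\{0,1\}$. The component of $c'$ orthogonal to $\bd_r$ has squared length $r'^2-\epsilon$. Since the gradient of $r$ is $-\bd_r$,
\[
r''=\Hess r(c',c')=-g(Sc',c')\leq-\coth(r)\,(r'^2-\epsilon).
\]
Hence $f=\cosh(r\circ c)$ satisfies $f''\leq\epsilon f$. For $\epsilon=1$ this integrates to $f(s)\leq f(0)\cosh s+f'(0)\sinh s$, which proves \eqref{it:ode}.

For \eqref{it:angle}, apply \eqref{eq:hinge} with $s=1$ to the reversed segment. The left-hand side is positive and $r_0>1$, so $\cosh\alpha\leq\coth r_0\coth 1\leq\coth^21$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $M$ be future timelike geodesically complete and satisfy $\CBA(1)$. Let $x\in C_p$.
\begin{enumerate}
\item Every future-directed causal broken geodesic starting at $\exp_px$ lifts to a curve in $C_p$ starting at $x$.
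\item Let $0<a<r(x)$. Every past-directed causal curve starting at $\exp_px$ lifts to $C_p$ from $x$, either entirely or until the lift reaches $\{r=a\}$.
\item The spacetime $C_p$ is globally hyperbolic, and future timelike and null geodesically complete.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a causal curve in $C_p$, defined on a half-open interval, along which $r$ stays in a compact subset of $(0,\infty)$. It has an endpoint in $C_p$, because $r$ is monotone and $\theta$ has finite length. As $\exp_p$ is a local diffeomorphism, a lift can therefore be continued as long as $r$ stays bounded and bounded away from zero. This proves (2). It also proves (1), since $r$ is increasing and is bounded on each geodesic piece by \autoref{lem:estimates}\eqref{it:ode}.

For the same reason, $r$ takes all positive values along each inextendible causal curve in $C_p$, so its level sets are Cauchy hypersurfaces. Finally, $r$ is bounded along a future-directed causal geodesic of finite affine length. Such a geodesic has an endpoint and can thus be extended.
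\end{proof}

\section{Completeness and global hyperbolicity}

In this section we prove \autoref{thm:A}. The main step is to show that the geodesic flow defines a proper action of $\R$ on $SM$.

\begin{pop}\label{pop:proper}
Let $M$ be timelike geodesically complete and satisfy $\CBA(1)$. For each compact set $A\subset SM$ there is $T_A<\infty$ such that $v\in A$ and $\phi_Tv\in A$ imply $T\leq T_A$.
\end{pop}

\begin{proof}
By completeness, the sets
\[
A_1=\phi_1\bigl(A(\delta(1))\bigr),\qquad A_2=\bigcup_{0\leq s\leq1}\phi_{-s}\bigl(A(\cosh^{-1}2)\bigr)
\]
are compact. Hence there is $\Lambda$ such that $-g(u_1,u_2)\leq\Lambda$ whenever $u_1\in A_1$ and $u_2\in A_2$ have the same foot point.

Let $v,\phi_Tv\in A$ with $T\geq2$. Set $p=\pi(v)$ and $y=(T,v)\in C_p$. Since $n\geq1$, there is a future-directed unit vector $w$ at $y$ with $\cosh\ma(w,\bd_r)=2$. As $\bd_r=\phi_Tv$ at $y$, we have $w\in A(\cosh^{-1}2)$. Consider the past-directed geodesic $s\mapsto\gamma_w(-s)$, $s\in[0,1]$, and its lift $\sigma$ starting at $y$. If $\sigma$ were defined on all of $[0,1]$, then \eqref{eq:hinge} would give
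\[
\cosh r(\sigma(1))\leq\cosh T\cosh1\,(1-2\tanh T\tanh1)<0,
\]
because $\tanh2\tanh1>1/2$. Therefore, by \autoref{lem:lift}, the lift reaches a point $z=\sigma(s)=(1,\theta)$ with $0<s\leq1$.

By \autoref{lem:estimates}\eqref{it:angular}, $\ma(\theta,v)\leq\delta(1)$, so the radial vector $\phi_1\theta$ at $z$ lies in $A_1$. The future-directed velocity $\phi_{-s}w$ of $\sigma$ at $z$ lies in $A_2$. We now run along $\sigma$ in the opposite direction, from $z$ to $y$, and apply \eqref{eq:hinge} again. This yields
\[
\cosh T\leq\cosh^21+\Lambda\sinh^21,
\]
and the right-hand side depends only on $A$.
\end{proof}

\begin{thm}\label{thm:gh}
Let $M$ be timelike geodesically complete and satisfy $\CBA(1)$. Then $M$ is globally hyperbolic and null geodesically complete.
\end{thm}

\begin{proof}
Fix $p,q\in M$ and vectors $u\in H_p$, $u'\in H_q$. Set $v_0=\phi_{-1}u$ and $o=\pi(v_0)$, so that $x=(1,v_0)\in C_o$ lies over $p$.

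\begin{claim}
There is a compact set $Q\subset C_o$ which contains the lift from $x$ of every future-directed causal broken geodesic from $p$ to $q$.
\end{claim}
\begin{claimproof}
Prolong such a curve by $\gamma_{u'}|_{[0,1]}$, and let $(T,v)$ be the endpoint of the lift of the prolonged curve. By items \eqref{it:angular} and \eqref{it:angle} of \autoref{lem:estimates},
\[
\ma(v,v_0)\leq\delta(1)\qquad\text{and}\qquad\ma(\phi_Tv,\phi_1u')\leq\alpha_0 .
\]
Thus $v$ and $\phi_Tv$ belong to a compact set $A$ which does not depend on the curve, and $T\leq T_A$ by \autoref{pop:proper}. The lift is contained in $Q=\{(r,\theta):1\leq r\leq T_A,\ \ma(\theta,v_0)\leq\delta(1)\}$.
\end{claimproof}

Suppose there is a closed causal curve through $p$. We may assume that it is a broken geodesic, and apply the claim with $q=p$ to its iterates. Their lifts end at points of $Q$ over $p$ with strictly increasing values of $r$. This is impossible, because a fiber of a local diffeomorphism meets a compact set in finitely many points. Hence $M$ is causal.

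Next, let $z_k\in J^+(p)\cap J^-(q)$. By the claim, there are lifts $\hat z_k$ of $z_k$ and $\hat q_k$ of $q$ in $Q$ such that $x\leq\hat z_k\leq\hat q_k$. After passing to a subsequence, they converge to points $\hat z$ and $\hat q$. The causal relation of the globally hyperbolic spacetime $C_o$ is closed, so $x\leq\hat z\leq\hat q$. Therefore $z_k$ subconverges to $\exp_o\hat z\in J^+(p)\cap J^-(q)$. A causal spacetime with compact causal diamonds is globally hyperbolic \cite{BS07}.

Finally, a future-directed null geodesic starting at $p$ lifts to $C_o$, where it extends to $[0,\infty)$ by \autoref{lem:lift}. The past case follows by reversing the time orientation.
\end{proof}

\begin{cor}\label{cor:closed}
A closed Lorentzian manifold whose sectional curvature is at least $\kappa>0$ on all timelike planes is timelike geodesically incomplete.
\end{cor}

\begin{proof}
A connected component of its time-oriented cover is a closed spacetime, and so is not globally hyperbolic.
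\end{proof}

\begin{cor}\label{cor:finite}
Let $M$ be as in \autoref{thm:gh} and have a compact Cauchy hypersurface. Then every group $\Gamma$ acting freely and properly discontinuously on $M$ by isometries is finite.
\end{cor}

\begin{proof}
After passing to a subgroup of index at most two, $\Gamma$ preserves the time orientation. By \autoref{thm:gh}, $M/\Gamma$ has a Cauchy hypersurface. Its preimage is a $\Gamma$-invariant Cauchy hypersurface of $M$. It is compact, since all Cauchy hypersurfaces of $M$ are homeomorphic. Hence $\Gamma$ is finite.
\end{proof}

\section{Timelike ideal boundary and causal boundary}

In this section we describe the future of a negatively curved complete spacetime at infinity. The following lemma will also be used in \autoref{sec:rigidity}. It says that a causal curve which goes from outside $I^+(x)$ to $J^+(x')$ has to pass through a fixed compact set.

\begin{lem}\label{lem:horizon}
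Let $M$ be future timelike geodesically complete and satisfy $\CBA(1)$, and let $x\ll x'$. Then there is a compact set $Q\subset I^+(x)$ such that every past-directed causal curve starting in $J^+(x')$ is contained in $I^+(x)$ or meets $Q$.
\end{lem}

\begin{proof}
Lifting a timelike broken geodesic from $x$ to $x'$, we obtain a point $(a,\theta_0)\in C_x$ over $x'$. Each $y\in J^+(x')$ then has a lift $(r,\theta)$ with $r\geq a$ and $\ma(\theta,\theta_0)\leq\delta(a)$. Lift the given curve from this point. If it lifts entirely, it lies in $\exp_x(C_x)\subset I^+(x)$. Otherwise it meets
\[
Q=\exp_x\bigl\{(a/2,\theta):\ma(\theta,\theta_0)\leq\delta(a)+\delta(a/2)\bigr\}.\qedhere
\]
\end{proof}

We recall the construction of \cite{BCP26}. Two maximizing future-directed unit speed timelike geodesic rays $\alpha,\beta$ are \textit{asymptotic} if, for some $c>0$, one has $\alpha(t)\ll\beta(t+c)$ and $\beta(t)\ll\alpha(t+c)$ for all $t\geq 0$. The set of equivalence classes is the \textit{future timelike ideal boundary} $\bd^+M$. All rays in a class $\xi$ have the same past $I^-(\xi)$, which is a terminal indecomposable past set (TIP), i.e., the past of a future-inextendible timelike curve.

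Let $M$ be as in \autoref{thm:gh} and \textit{future one-connected}, i.e., any two future-directed timelike curves with the same endpoints are homotopic through such curves. Since $M$ is globally hyperbolic, chronologically related points are joined by exactly one timelike geodesic \cite[Theorem~11.16]{BEE96}, and $M$ satisfies $\CBA(0)$ globally \cite[Corollary~4.9]{EG25}. Thus $\exp_p$ identifies $C_p$ with $I^+(p)$, we have $r=\tau(p,\cdot)$, and the results of \cite{BCP26} apply. We use two of them: each $p\in I^-(\xi)$ is the origin of a ray in the class $\xi$ \cite[Proposition~3.9]{BCP26}, and points with different pasts have infinite angular distance \cite[Proposition~5.2]{BCP26}.

Define $e_p\colon H_p\to\bd^+M$ by sending $v$ to the class of $\gamma_v$. In the \textit{cone topology} on $\bd^+M$, a neighborhood basis at $\xi$ is given by the sets $e_p(B)$, where $e_p(v)=\xi$ and $B\subset H_p$ is an open ball centered at $v$.

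\begin{thm}\label{thm:boundary}
Let $M$ be timelike geodesically complete, future one-connected, and satisfy $\CBA(1)$.
\begin{enumerate}
\item The map $\xi\mapsto I^-(\xi)$ is a bijection from $\bd^+M$ onto the set of TIPs. In particular, distinct points of $\bd^+M$ have infinite angular distance.
\item With the cone topology, $\bd^+M$ is a topological $n$-manifold, and each $e_p$ is a homeomorphism onto an open subset.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $c$ be a future-inextendible timelike curve and $p\ll c(0)$. Along $c$ we have $r\to\infty$, and $\theta$ converges to some $v\in H_p$ by \autoref{lem:estimates}\eqref{it:angular}. We show that $I^-(c)=I^-(\gamma_v)$. For each $t>0$, the open set $I^+(\gamma_v(t))$ contains all $(r,\theta)$ with $r\geq t+1$ and $\theta$ close to $v$, so it meets $c$. Conversely, let $x\ll x'$ be points of $c$ and take $Q$ from \autoref{lem:horizon}. The radial segment from $p$ to any later point of $c$ meets $Q$, because $p\notin I^+(x)$. These segments converge to $\gamma_v$, so $\gamma_v$ meets $Q\subset I^+(x)$. This proves surjectivity.

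If $v\neq v'$ in $H_p$ and $\delta(t)<\ma(v,v')$, then $\gamma_v(t)\notin I^-(\gamma_{v'})$, again by \autoref{lem:estimates}\eqref{it:angular}. Two classes with the same past have representatives starting at a common point, so they coincide.

(2) By (1), each $e_p$ is injective. Let $p\ll x$. The proof of (1) shows that
\[
e_p^{-1}\circ e_x(w)=\lim_{t\to\infty}\theta(\gamma_w(t)),\qquad w\in H_x,
\]
where $\theta$ is the angular coordinate of $C_p$. The convergence is uniform, with error at most $\delta(t)$. Hence $e_p^{-1}\circ e_x$ is continuous and injective, and it is open by invariance of domain. Any two points of $I^-(\xi)$ have a common future point in $I^-(\xi)$. Therefore the maps $e_p$ form an atlas which induces the cone topology. A countable dense set of points $p$ suffices to cover $\bd^+M$.

It remains to check the Hausdorff property. Suppose that $\xi_k$ converges to both $\xi$ and $\xi'$. Let $x\ll x'$ be in $I^-(\xi)$, take $Q$ from \autoref{lem:horizon}, and let $q\in I^-(\xi')$. For large $k$ we have $x',q\in I^-(\xi_k)$, and the rays from $q$ to $\xi_k$ converge to the ray from $q$ to $\xi'$. Either $x\ll q$, or all these rays meet $Q$ at parameters bounded by $\max_Q\tau(q,\cdot)$, and then so does their limit. In both cases $x\in I^-(\xi')$. By symmetry $I^-(\xi)=I^-(\xi')$, so $\xi=\xi'$.
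\end{proof}

\section{Rigidity of de Sitter space}\label{sec:rigidity}

In this section we prove \autoref{thm:B}. That unbounded sequences of isometries constrain the curvature of degenerate planes is a familiar principle of Lorentzian dynamics; see \cite{Zeg99}. Our task is to show that it applies to every null direction at every point. We need the following fact.

\begin{lem}\label{lem:achronal}
Let $M$ be future timelike geodesically complete and satisfy $\CBA(1)$. Then every null geodesic in $C_p$ is achronal.
\end{lem}

\begin{proof}
Suppose that $x=(\rho,\theta)$ and $y$ are joined in $C_p$ both by a future-directed null geodesic $\eta\colon[0,1]\to C_p$ and by a future-directed timelike broken geodesic $\beta$, of length $L>0$. For $t\in[0,\rho)$ let $p_t=\gamma_\theta(t)$. The point $x_t=(\rho-t,\phi_t\theta)\in C_{p_t}$ lies over $\exp_px$. Project $\eta$ and $\beta$ to $M$, lift them to $C_{p_t}$ from $x_t$, and call the endpoints $w_\eta(t)$ and $w_\beta(t)$.

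By \autoref{lem:rauch}, the map $\Phi(w)=(\pi(w),\exp w)$ is a local diffeomorphism from the set of future-directed timelike vectors in $TM$ to $M\times M$. Hence the lifts depend continuously on $t$. Both $w_\eta$ and $w_\beta$ are continuous $\Phi$-lifts of the path $t\mapsto(p_t,\exp_py)$, and both equal $y$ at $t=0$. So they agree for all $t$. However, \autoref{lem:estimates} gives $r(w_\beta(t))\geq L$ and
\[
\cosh r(w_\eta(t))\leq\cosh(\rho-t)-g(\eta'(0),\phi_\rho\theta)\sinh(\rho-t)\xrightarrow{t\to\rho}1,
\]
which is a contradiction.
\end{proof}

\begin{pop}\label{pop:null}
Let $M$ be timelike geodesically complete, satisfy $\CBA(1)$, and have cocompact isometry group. Then $g(R(e,l)l,e)=0$ for every null vector $l$ and every $e\in l^\perp$.
\end{pop}

\begin{proof}
The group $G$ of isometries preserving the time orientation also acts cocompactly. Choose a compact set $A_0\subset SM$ with $\pi(GA_0)=M$. Call a subset of $SM$ \textit{$G$-bounded} if it is contained in $GA$ for some compact set $A$. This property is preserved by changing the vectors by a bounded angle and, by completeness, by flowing for a bounded time. On a $G$-bounded set the operators $\Rc_v$ have bounded norm.

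We may assume that $l$ is future-directed. Choose $p$ and $\theta_0\in H_p$ such that $z=(1,\theta_0)\in C_p$ lies over the foot point of $l$. From now on we work in the globally hyperbolic spacetime $C_p$, whose time separation $\tau$ is finite and continuous. Let $\eta\colon[-\varepsilon,\infty)\to C_p$ be the null geodesic with $\eta(0)=z$ and $\eta'(0)=l$. It is future-inextendible, so $r\to\infty$ along it.

Let $y_k$ be the endpoint of a timelike geodesic segment of length $1$ which starts at $\eta(k)$ with velocity in $GA_0$. By \autoref{lem:estimates}\eqref{it:angle}, the vectors $\bd_r|_{y_k}$ form a $G$-bounded set. The function $t\mapsto\tau((t,\theta_0),y_k)$ is at least $1$ at $t=1$ and vanishes for large $t$. Hence there is $z_k=(t_k,\theta_0)$ with $t_k\geq1$ and $\tau(z_k,y_k)=1$. Let $\sigma_k\colon[0,1]\to C_p$ be a maximizing geodesic from $z_k$ to $y_k$, and put $w_k=\sigma_k'(0)$. By \autoref{lem:estimates}\eqref{it:angle} again, the vectors $\sigma_k'(1)$ form a $G$-bounded set, and then so do the $w_k$. Therefore
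\begin{equation}\label{eq:bounded}
\sup_k\|\Rc_{w_k}\|<\infty .
\end{equation}

\begin{claim}
If $x\ll x'$ and $x'\leq y_k$ for infinitely many $k$, then $x\ll\eta(\lambda)$ for some $\lambda\geq0$.
\end{claim}
\begin{claimproof}
Apply \autoref{lem:horizon} in the spacetime $C_p$ to the past-directed curve which runs from $y_k$ to $\eta(k)$ and then along $\eta$ to $z$. If the curve is contained in $I^+(x)$, we are done. Otherwise it meets $Q\subset I^+(x)$. On its first piece $r\geq r(\eta(k))$, so for large $k$ it can only meet $Q$ along $\eta$.
\end{claimproof}

We deduce first that $z_k\to z$. Otherwise there are points $z\ll x\ll x'$ on the radial geodesic through $z$ such that $x'\leq z_k\leq y_k$ for infinitely many $k$. The claim then gives $z\ll\eta(\lambda)$, contrary to \autoref{lem:achronal}.

Next, no subsequence of $w_k$ converges, since $y_k=\gamma_{w_k}(1)$ and $r(y_k)\to\infty$. Hence $E_k=-g(w_k,\bd_r)\to\infty$, and along a subsequence $w_k/E_k$ converges to a future-directed null vector $\tilde l$ at $z$. Let $\zeta$ be the null geodesic with $\zeta'(0)=\tilde l$, so that $\sigma_k(1/E_k)\to\zeta(1)$. Suppose that $\tilde l$ is not proportional to $l$. Then the concatenation of $\eta|_{[-\varepsilon,0]}$ and $\zeta|_{[0,1]}$ has a corner, and we can choose points
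\[
\eta(-\varepsilon)\ll x\ll x'\ll\zeta(1).
\]
For large $k$ in the subsequence, $x'\ll\sigma_k(1/E_k)\leq y_k$. The claim gives $\eta(-\varepsilon)\ll\eta(\lambda)$, again contrary to \autoref{lem:achronal}. So $\tilde l$ is proportional to $l$.

Finally, let $e\in l^\perp$ and choose vectors $e_k\to e$ at $z_k$. Since $g(e_k,w_k)/E_k\to g(e,\tilde l)=0$, we may add to $e_k$ a multiple of $\bd_r$ tending to zero and assume that $e_k\perp w_k$. By \eqref{eq:bounded},
\[
g(R(e,\tilde l)\tilde l,e)=-\lim_{k\to\infty}E_k^{-2}\,g(\Rc_{w_k}e_k,e_k)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \autoref{thm:B}]
In dimension at least three, the identity in \autoref{pop:null} implies that the sectional curvature is constant at each point \cite{DN80,Har82}. By Schur's lemma, $M$ has constant positive curvature. A timelike geodesically complete, locally symmetric Lorentzian manifold is geodesically complete \cite{Laf88}. Hence $M$ is the quotient of a de Sitter space in $\R^{1,n+1}$ by a group $\Gamma\subset O(1,n+1)$ which preserves the time orientation and is finite by \autoref{cor:finite}.

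The group $\Gamma$ fixes a timelike vector of $\R^{1,n+1}$ and acts freely on the unit sphere in its orthogonal complement. If $\Gamma$ were non-trivial, its fixed subspace would thus be a timelike line. The normalizer of $\Gamma$ would preserve this line and be compact. All isometries of $M$ lift to this normalizer, and $M$ is non-compact, so the action could not be cocompact. Hence $\Gamma$ is trivial.
\end{proof}

\section{Group actions on Lorentzian length spaces}\label{sec:synthetic}

In this section we prove \autoref{thm:C}. Let $Y$ be a globally hyperbolic and regular Lorentzian length space in the sense of \cite{KS18}. Then $\tau$ is finite and continuous, the sets $I^\pm(x)$ are open and non-empty, and any two points $x\ll y$ are joined by a timelike maximizer $[x,y]$.

We say that $Y$ \textit{satisfies $\CBA(1)$ globally} if, in every timelike triangle, the time separation between points on different sides is at least the one between the corresponding points of a comparison triangle in the de Sitter plane. Let $m$ be the midpoint of $[x,x']$ and $\ell=\tau(x,x')$. If $x'\ll y$, this condition gives
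\begin{equation}\label{eq:mid}
2\cosh(\ell/2)\cosh\tau(m,y)\geq\cosh\tau(x,y)+\cosh\tau(x',y),
\end{equation}
and the time-reversed inequality holds if $y\ll x$. Indeed, equality holds in the de Sitter plane in $\R^{1,2}$, where $\cosh\tau$ is the scalar product and $2\cosh(\ell/2)\,m=x+x'$.

\begin{dfn}
The space $Y$ is \textit{finitely compact} if, for all $x\ll y$ and $B>0$, the sets
\[
\{z\in J^+(y):\tau(x,z)\leq B\}\qquad\text{and}\qquad\{z\in J^-(x):\tau(z,y)\leq B\}
\]
are compact. A \textit{null ray} is a future-directed causal curve $\eta\colon[0,\infty)\to Y$ whose image is achronal and not contained in a compact set. An \textit{isometry} is a homeomorphism which preserves $\leq$ and $\tau$. A group $\Gamma$ acts \textit{properly} if, for each compact set $A$, only finitely many $\gamma\in\Gamma$ satisfy $A\cap\gamma A\neq\varnothing$.
\end{dfn}

Finite compactness is the completeness condition of \cite{Bee76}. In globally hyperbolic spacetimes it is equivalent to completeness of timelike rays \cite{HR26}. The next lemma replaces the estimates in the proof of \autoref{pop:proper}.

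\begin{lem}\label{lem:edge}
Let $Y$ satisfy $\CBA(1)$ globally. Let $m$ be the midpoint of $[a,p]$ and $\ell=\tau(a,p)>0$. If $p\ll y$, $m\leq z\leq y$ and $\tau(m,z)=0$, then
\[
\cosh\tau(a,z)\leq 8\cosh^2(1/2)\cosh(\ell/2).
\]
\end{lem}

\begin{proof}
Replacing $y$ by a point in its chronological future, we may assume that $z\ll y$. By continuity of $\tau$, there is $m'\in[a,m]$ with $a\ll m'\ll m$ and $\tau(m',z)\leq1$. Let $w$ be the midpoint of $[m',z]$ and put $c=2\cosh(1/2)$. We apply \eqref{eq:mid} and its time reverse to the triangles $\triangle am'z$, $\triangle m'zy$ and $\triangle apy$, and obtain
\begin{align*}
c\cosh\tau(a,w)&\geq\cosh\tau(a,z),\\
c\cosh\tau(w,y)&\geq\cosh\tau(m',y)\geq\cosh\tau(m,y),\\
2\cosh(\ell/2)\cosh\tau(m,y)&\geq\cosh\tau(a,y).
\end{align*}
The reverse triangle inequality gives $\cosh\tau(a,y)\geq\cosh\tau(a,w)\cosh\tau(w,y)$. Multiplying these four inequalities and cancelling, we get $\cosh\tau(a,z)\leq2c^2\cosh(\ell/2)$.
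\end{proof}

\begin{proof}[Proof of \autoref{thm:C}]
The set $A$ is covered by finitely many sets $I^+(p_i)$, and also by finitely many sets $I^-(q_j)$. It therefore suffices to show that, for fixed $p$ and $q$, only finitely many $\gamma\in\Gamma$ satisfy $p\ll\gamma q$.

Choose $a\ll p$ and $b\gg q$, and let $m_1$ and $m_2$ be the midpoints of $[a,p]$ and $[q,b]$. Let $\eta$ be a null ray starting at $m_1$. Suppose that $p\ll\gamma q$. Since $J^+(m_1)\cap J^-(\gamma m_2)$ is compact, $\eta$ has a last point $z$ in this set. We have $\tau(m_1,z)=0$ because $\eta$ is achronal, and $\tau(z,\gamma m_2)=0$ because $I^-(\gamma m_2)$ is open.

Apply \autoref{lem:edge} to $z$ with $y=\gamma m_2$, and its time reverse to $\gamma^{-1}z$ with $y=\gamma^{-1}m_1$. For a constant $B$ independent of $\gamma$, we find that
\[
z\in Q_1=\{x\in J^+(m_1):\tau(a,x)\leq B\},\qquad
\gamma^{-1}z\in Q_2=\{x\in J^-(m_2):\tau(x,b)\leq B\}.
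\]
Both sets are compact, and $Q_1\cap\gamma Q_2\neq\varnothing$. By properness, there are only finitely many such $\gamma$.

If $\Gamma A=Y$ for a compact set $A$, then $J^+(A)$ is covered by finitely many translates of $A$. This is impossible, since $J^+(A)$ contains a null ray.
\end{proof}

\begin{rem}
The assumption on null rays cannot be dropped. The one-dimensional space $\R$ with $\tau(s,t)=\max\{t-s,0\}$ satisfies all other hypotheses and has a proper cocompact action of $\Z$.
\end{rem}

\section{Splitting of non-positively curved spacetimes}

In this section we prove \autoref{thm:D}. We construct a function on $SM$ which measures the angle to an invariant set of directions, and show that it is preserved by parallel transport. This strategy is borrowed from the Riemannian rank rigidity theorem \cite{Bal85,EH90}. In Lorentzian signature the function is proper, and so the holonomy group is bounded.

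Throughout the section, $M$ satisfies $\CBA(0)$ and the initial velocities of bounded geodesics form a non-meagre set. Completeness is not assumed. Exhaust $SM$ by compact sets $A_j$. For each $j$, the vectors whose whole orbit lies in $A_j$ form a closed set, and these orbits are complete. One of these sets has non-empty interior $W$. Then $W$ is invariant under the geodesic flow, and its closure $Z$ is compact and invariant. Fix a complete Riemannian metric $h$ on $M$, and $\varepsilon>0$ smaller than its injectivity radius at all points of $\pi(Z)$.

\begin{lem}\label{lem:fields}
For each $v\in Z$ there is a Lipschitz vector field $V$ on the ball $B_h(\pi(v),\varepsilon)$, with Lipschitz constant independent of $v$, such that:
\begin{enumerate}
\item $V$ takes values in $Z$ and $V(\pi(v))=v$;
\item $-g(V,c')$ is non-decreasing along every future-directed timelike geodesic $c$ in the ball.
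\end{enumerate}
\end{lem}

\begin{proof}
The Liouville measure of $W$ is finite, so recurrent vectors are dense in $W$ by Poincar\'e's theorem. By the Arzel\`a--Ascoli theorem it suffices to treat a recurrent vector $v\in W$. There are then $\omega>0$ and arbitrarily large $T$ such that the ball $B$ of radius $\omega$ around $\phi_Tv$, in its fiber of $SM$, is contained in $W$.

Consider the map $(r,\theta)\mapsto\gamma_\theta(-r)$ on $D=(1,\infty)\times B$. It sends $(T,\phi_Tv)$ to $\pi(v)$, and the time reverse of \autoref{lem:rauch} applies to it. The field $V=-\bd_r$ corresponds to the vectors $\phi_{-r}\theta\in W$. Since $Z$ is compact, $\nabla V=-S$ with $0\leq S\leq C$, and $h$ is uniformly equivalent on $D$ to $dr^2+g_r$. Here and below $C$ depends only on $Z$ and $h$.

Lift a curve of $h$-length at most $\varepsilon$ from $\pi(v)$ to $D$, starting at $(T,\phi_Tv)$. Along the lift, $r$ varies by at most $C\varepsilon$. As $g_r\geq r^2g_H$, the coordinate $\theta$ varies by at most $C\varepsilon/(T-C\varepsilon)$. For large $T$ the lift therefore stays in a compact subset of $D$ and exists on the whole interval. Lifting the radial $h$-geodesics, we obtain a smooth local inverse of our map on $B_h(\pi(v),\varepsilon)$, and we use it to transfer $V$ to this ball. The field has uniformly bounded covariant derivative and satisfies (1). Item (2) follows from
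\[
\frac{d}{dt}\bigl(-g(V,c')\bigr)=g(Sc',c')\geq0.\qedhere
\]
\end{proof}

By \autoref{lem:fields}, the compact set $\pi(Z)$ is open. Hence $M=\pi(Z)$ is compact, and we can define
\[
N\colon SM\to[1,\infty),\qquad N(u)=\max\{-g(u,v): v\in Z\cap H_{\pi(u)}\}.
\]

\begin{pop}\label{pop:parallel}
The function $N$ is locally Lipschitz, has compact sublevel sets, and is invariant under parallel transport.
\end{pop}

\begin{proof}
Given $u\in SM$, let $v$ realize the maximum and let $V$ be the field of \autoref{lem:fields}. Then
\[
N(u')\geq-g\bigl(u',V(\pi(u'))\bigr)
\]
whenever $\pi(u')$ is in the domain of $V$, with equality at $u'=u$. This shows that $N$ is locally Lipschitz. It also gives $N(\phi_tu)\geq N(u)$ for small $t\geq0$, so $N$ is non-decreasing along the flow. The set $\{N\leq c\}$ is closed and contained in $Z(\cosh^{-1}c)$, hence compact. In particular, $\phi_{-t}$ is defined on all of $SM$ for $t\geq0$ and maps $\{N\leq c\}$ into itself.

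Suppose that $N(\phi_{-t}u)<c<N(u)$ for some $t>0$. Then $u$ has a neighborhood $O$, disjoint from $\{N\leq c\}$, such that
\[
\phi_{-t}\bigl(O\cup\{N\leq c\}\bigr)\subset\{N\leq c\}.
\]
This is impossible, since $\phi_{-t}$ is injective and preserves the Liouville measure. So $N$ is constant along orbits, and all orbits are complete and relatively compact.

Let $u$ be a point where $N$ is differentiable. Then $N$ is differentiable along the orbit of $u$, and $dN$ is invariant under the flow and vanishes in the flow direction. A normal Jacobi field $J$ along $\gamma_u$ corresponds to a flow-invariant vector field along the orbit, with horizontal part $J$ and vertical part $J'$. Write
\[
dN(J,J')=g(P,J)+g(F,J'),
\]
where $P$ and $F$ are normal vector fields along $\gamma_u$. They are smooth by the invariance of $dN$. They are bounded because the orbit is relatively compact and $N$ is locally Lipschitz. The expression above is constant in $t$ for every $J$. Differentiating it, we obtain $P=-F'$ and $P'=-\Rc F$. Hence $F''=\Rc F$, and
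\[
g(F,F)''=2g(F',F')+2g(\Rc F,F)\geq0 .
\]
A bounded convex function on $\R$ is constant, so $F'=0$ and $P=0$.

By Rademacher's theorem, $dN$ thus vanishes on all horizontal vectors almost everywhere. By Fubini's theorem in flow boxes and continuity, $N$ is invariant under the flow of the horizontal lift of any smooth vector field on $M$. This is invariance under parallel transport.
\end{proof}

\begin{proof}[Proof of \autoref{thm:D}]
Assume that the bounded geodesics form a non-meagre set. We have seen that $M$ is compact. By \autoref{pop:parallel}, the holonomy group at $p$ preserves a non-empty compact subset of the hyperbolic space $H_p$, so it fixes its circumcenter. This yields a parallel unit timelike vector field $U$. Conversely, if $M$ is compact and has such a field, then $g(U,\gamma')$ is constant along each geodesic $\gamma$, and all timelike geodesics are bounded.

In this situation the Riemannian metric $g+2U^\flat\otimes U^\flat$ is complete and has the same Levi-Civita connection as $g$. By the de Rham theorem, the universal cover is $(\R\times X,-dt^2+g_X)$, with $X$ complete and simply connected. For orthonormal vectors $e,e'$ tangent to $X$ and $v=\cosh(s)\,U+\sinh(s)\,e$, we have $0\leq g(\Rc_ve',e')=-\sinh^2(s)\,K_X(e,e')$. Hence $X$ is a Hadamard manifold.
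\end{proof}

\section{Examples}

In this final section we show that the theorems above apply to a large class of spacetimes and that their hypotheses are needed. The curvatures are computed with the warped product formulas of \cite[Ch.~7]{ON83}.

\begin{exa}\label{ex:warped}
Let $X$ be a complete Riemannian manifold with $K_X\leq1$. The metric $-dt^2+\cosh^2(t)\,g_X$ on $\R\times X$ is timelike geodesically complete. Let $v=\cosh(s)\,\bd_t+\sinh(s)\,e$, with $e$ a unit vector tangent to $X$. Then $\Rc_v$ has the eigenvalue $1$ in the plane spanned by $\bd_t$ and $e$, and for unit vectors $e'$ orthogonal to this plane
\[
g(\Rc_ve',e')=\cosh^2s-\sinh^2s\;\frac{\sinh^2t+K_X(e,e')}{\cosh^2t}\geq1 .
\]
Thus every closed connected manifold is a Cauchy hypersurface of a spacetime as in \autoref{thm:A}. In particular, the fundamental group need not be finite.
\end{exa}

\begin{exa}
Compact Lorentzian manifolds of constant curvature are complete \cite{Kli96}, but in variable curvature completeness has to be assumed. The metric $-dt^2+e^{2t}dx^2+e^{-2t}dy^2$ on $\R^3$ is left-invariant for the group $\mathrm{Sol}$, which has cocompact lattices. Consider a timelike plane whose bivector has components $a,b,c$ along the coordinate planes $tx$, $ty$, $xy$, in the associated orthonormal frame. Its curvature is
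\[
\frac{a^2+b^2+c^2}{a^2+b^2-c^2}\geq1 .
\]
Hence there are closed, necessarily incomplete, spacetimes satisfying $\CBA(1)$.

Completeness in one time direction does not give global hyperbolicity either. The quotient of the metric $-dt^2+e^{2t}dx^2$ by the map $(t,x)\mapsto(t+1,e^{-1}x)$ has curvature $1$, is future timelike geodesically complete, and contains a closed timelike geodesic.
\end{exa}

\begin{exa}
The hypothesis of \autoref{thm:A} cannot be weakened to $\CBA(0)$ together with a Ricci bound. Take the product of a de Sitter space of curvature $1$ with a spacelike line. Divide it by the isometry which translates a timelike geodesic of the first factor by $2$ and the second factor by $1$. The quotient is geodesically complete, satisfies $\CBA(0)$ and $\Ric(v,v)\leq-1$ for all $v\in SM$, and contains a closed timelike geodesic.
\end{exa}

\begin{exa}\label{ex:cw}
The metric $-2\,du\,dv+e^{2u}dx^2+e^{-2u}dy^2$ on $\R^4$ is a geodesically complete Cahen--Wallach metric. It is left-invariant for $\mathrm{Sol}\times\R$, so it has closed quotients; see \cite{KO19}. Its curvature is given by
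\[
g(R(b,a)a,b)=-\bigl|du(a)\,b_\perp-du(b)\,a_\perp\bigr|^2,
\]
where $\perp$ denotes the $(x,y)$-component. Hence it satisfies $\CBA(0)$. Since $\Rc_a\neq0$ for every unit timelike vector $a$, there is no parallel timelike vector field. By \autoref{thm:D}, a generic timelike geodesic in each closed quotient is complete but unbounded.
\end{exa}

\begin{rem}\label{rem:open}
The metric of \autoref{ex:cw} has the parallel null vector field $\bd_v$. We do not know whether the universal cover of every closed, timelike geodesically complete spacetime satisfying $\CBA(0)$ carries a non-zero parallel causal vector field.
\end{rem}

\begin{thebibliography}{BKOR25}

\bibitem[AH98]{AH98} L.~Andersson and R.~Howard. Comparison and rigidity theorems in semi-Riemannian geometry. \textit{Comm. Anal. Geom.}, 6:819--877, 1998.

\bibitem[Bal85]{Bal85} W.~Ballmann. Nonpositively curved manifolds of higher rank. \textit{Ann. of Math.}, 122:597--609, 1985.

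\bibitem[BBC$^+$26]{BBC26} J.~Barton, T.~Beran, M.~Che, S.~Gieger, J.~R\"ohrig, and F.~Rott. A splitting theorem for non-positively curved Lorentzian spaces. arXiv:2601.14058, 2026.

\bibitem[BCP26]{BCP26} S.~Burgos, M.~Che, and M.~Prados-Abad. Timelike ideal boundary of non-positively curved Lorentzian spaces. arXiv:2606.02496, 2026.

\bibitem[Bee76]{Bee76} J.~K. Beem. Globally hyperbolic space-times which are timelike Cauchy complete. \textit{Gen. Relativity Gravitation}, 7:339--344, 1976.

\bibitem[BEE96]{BEE96} J.~K. Beem, P.~E. Ehrlich, and K.~L. Easley. \textit{Global Lorentzian geometry}. Marcel Dekker, second edition, 1996.

\bibitem[BKOR25]{BKOR25} T.~Beran, M.~Kunzinger, A.~Ohanyan, and F.~Rott. The equivalence of smooth and synthetic notions of timelike sectional curvature bounds. \textit{Proc. Amer. Math. Soc.}, 153, 2025.

\bibitem[BS87]{BS87} K.~Burns and R.~Spatzier. Manifolds of nonpositive curvature and their buildings. \textit{Publ. Math. IH\'ES}, 65:35--59, 1987.

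\bibitem[BS07]{BS07} A.~N. Bernal and M.~S\'anchez. Globally hyperbolic spacetimes can be defined as `causal' instead of `strongly causal'. \textit{Classical Quantum Gravity}, 24:745--749, 2007.

\bibitem[CM62]{CM62} E.~Calabi and L.~Markus. Relativistic space forms. \textit{Ann. of Math.}, 75:63--76, 1962.

\bibitem[DN80]{DN80} M.~Dajczer and K.~Nomizu. On sectional curvature of indefinite metrics II. \textit{Math. Ann.}, 247:279--282, 1980.

\bibitem[EG25]{EG25} D.~Er\"os and S.~Gieger. A synthetic Lorentzian Cartan--Hadamard theorem. arXiv:2506.22197, 2025.

\bibitem[EH90]{EH90} P.~Eberlein and J.~Heber. A differential geometric characterization of symmetric spaces of higher rank. \textit{Publ. Math. IH\'ES}, 71:33--44, 1990.

\bibitem[EsH90]{EsH90} J.-H. Eschenburg and E.~Heintze. Comparison theory for Riccati equations. \textit{Manuscripta Math.}, 68:209--214, 1990.

\bibitem[Fla75]{Fla75} F.~J. Flaherty. Lorentzian manifolds of nonpositive curvature II. \textit{Proc. Amer. Math. Soc.}, 48:199--202, 1975.

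\bibitem[GKP72]{GKP72} R.~Geroch, E.~H. Kronheimer, and R.~Penrose. Ideal points in space-time. \textit{Proc. Roy. Soc. London Ser. A}, 327:545--567, 1972.

\bibitem[Har82]{Har82} S.~G. Harris. A triangle comparison theorem for Lorentz manifolds. \textit{Indiana Univ. Math. J.}, 31:289--308, 1982.

\bibitem[HR26]{HR26} \textit{A Hopf--Rinow-type theorem for globally hyperbolic spacetimes}. Preprint, arXiv:2612.13819, 2026.

\bibitem[Kli96]{Kli96} B.~Klingler. Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante. \textit{Math. Ann.}, 306:353--370, 1996.

\bibitem[KO19]{KO19} I.~Kath and M.~Olbrich. Compact quotients of Cahen--Wallach spaces. \textit{Mem. Amer. Math. Soc.}, 262, 2019.

\bibitem[Kob01]{Kob01} T.~Kobayashi. Discontinuous groups for non-Riemannian homogeneous spaces. In \textit{Mathematics Unlimited: 2001 and Beyond}, pages 723--747. Springer, 2001.

\bibitem[KS18]{KS18} M.~Kunzinger and C.~S\"amann. Lorentzian length spaces. \textit{Ann. Global Anal. Geom.}, 54:399--447, 2018.

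\bibitem[Kul79]{Kul79} R.~S. Kulkarni. The values of sectional curvature in indefinite metrics. \textit{Comment. Math. Helv.}, 54:173--176, 1979.

\bibitem[Laf88]{Laf88} J.~Lafuente L\'opez. A geodesic completeness theorem for locally symmetric Lorentz manifolds. \textit{Rev. Mat. Univ. Complut. Madrid}, 1:101--110, 1988.

\bibitem[Min26]{Min26} E.~Minguzzi. Global hyperbolicity meets order completeness. arXiv:2608.03476, 2026.

\bibitem[Muk11]{Muk11} J.~Mukuno. Properly discontinuous isometric group actions on inhomogeneous Lorentzian manifolds. arXiv:1103.0847, 2011.

\bibitem[Muk14]{Muk14} J.~Mukuno. On the fundamental group of a complete globally hyperbolic Lorentzian manifold with a lower bound for the curvature tensor. arXiv:1409.0957, 2014.

\bibitem[Muk17]{Muk17} J.~Mukuno. On the fundamental group of semi-Riemannian manifolds with positive curvature tensor. arXiv:1704.04944, 2017.

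\bibitem[O'N83]{ON83} B.~O'Neill. \textit{Semi-Riemannian geometry with applications to relativity}. Academic Press, 1983.

\bibitem[Zeg99]{Zeg99} A.~Zeghib. Isometry groups and geodesic foliations of Lorentz manifolds. Part I: Foundations of Lorentz dynamics. \textit{Geom. Funct. Anal.}, 9:775--822, 1999.

\end{thebibliography}

\end{document}
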